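\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Setup}[Theorem]{Setup}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\operatorname{Err}}

\title{Does the Boltzmann equation need random positions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

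\begin{document}
\maketitle

\begin{abstract}
We derive the Boltzmann equation, for short times, from a gas of hard spheres
whose initial positions are deterministic and whose initial velocities are
independent. The positions need only have a limiting density and a bounded Riesz
energy of some order larger than $d-1$, and this exponent is sharp. The result
covers spheres started on a lattice. It also shows that every microstate with
such positions and a suitable macroscopic profile follows the Boltzmann equation
once its velocities are perturbed by an arbitrarily small independent noise. The
time of validity does not depend on the size of the noise.
\end{abstract}

\section{Introduction}

Consider $N$ hard spheres of diameter $\eps$ in $\R^d$, $d\ge2$, in the
Boltzmann--Grad scaling $N\eps^{d-1}=1$. Sphere $i$ starts at $x_i$ with velocity
$v_i$, and its center at time $t$ is $y_i(t)$. When two spheres touch, with line
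of centers $\omega\in S^{d-1}$, their velocities $v,v_*$ become
\begin{equation}\label{rule}
v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .
\end{equation}
A basic problem of kinetic theory is to decide for which initial states the
empirical measure $\mu_N(t)=N^{-1}\sum_i\delta_{(y_i(t),\dot y_i(t))}$ is close
to a solution of the Boltzmann equation
\begin{equation}\label{boltz}
\partial_tf+v\cdot\nabla_xf=\iint(f'f_*'-ff_*)\,((v-v_*)\cdot\omega)_-\,
d\omega\,dv_*,\qquad f(0)=f_0 .
\end{equation}
Convergence of $\mu_N(0)$ is not enough, as Loschmidt's reversal of velocities
shows.

The usual assumption is that the points $(x_i,v_i)$ are i.i.d., or form a Poisson
process, conditioned not to overlap. Under it, Lanford \cite{Lanford} derived
\eqref{boltz} for short times (see also \cite{GST}), and Deng, Hani and Ma
\cite{DHM} reached the whole lifespan of a regular solution. Qi \cite{Qi} allows
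singular densities $f_0$ with the same kind of random initial state. More general
initial laws are treated in \cite{BGSS1,Denlinger}, but their marginals must
still have uniformly bounded densities. All these proofs integrate over the
initial positions.

This leaves open whether the positions have to be random at all. To our
knowledge, the question is unanswered even for spheres released from a lattice
with independent velocities, although lattices have served as initial positions
since the first simulations \cite{AW}. There is some reason for caution: when
scatterers are \emph{fixed} on a lattice, the linear Boltzmann equation fails
\cite{Golse}. We show that on Lanford's time scale no randomness in the positions
is needed.

For each $N$ let $x_1,\dots,x_N$ be deterministic points at mutual distances
greater than $\eps$. To let the velocity law vary from sphere to sphere, we attach
deterministic \emph{marks} $a_i\in\R^m$ and take the $v_i$ independent with
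densities $p_i=p(a_i,\cdot)$, where $p$ is a fixed bounded continuous function.
The dependence of $x_i$ and $a_i$ on $N$ is suppressed, and $N$ may run through a
subsequence. We assume the following.
\begin{itemize}
\item[(H1)] $N^{-1}\sum_i\delta_{(x_i,a_i)}$ converges weakly to a probability
measure $\rho(x)\,dx\,\Pi_x(da)$. With
$f_0(x,v)=\rho(x)\int p(a,v)\,\Pi_x(da)$, we have
$N^{-1}\sum_i\E|v_i|^2\to\iint|v|^2f_0$.
\item[(H2)] For some $\beta,M>0$, the function $e^{\beta|v|^2}f_0$ is integrable
and bounded by $M$.
\item[(H3)] $\sup_NN^{-2}\sum_{i\ne j}|x_i-x_j|^{-\alpha}<\infty$ for some
$\alpha>d-1$.
\end{itemize}
By a \emph{solution} of \eqref{boltz} on $[0,T]$ we mean a weak solution $f\ge0$
such that, for some $c>0$, $e^{c|v|^2}f(t)$ is bounded in $L^1\cap L^\infty$
uniformly in $t$.

\begin{Theorem}\label{main}
Assume {\rm(H1)--(H3)}. The dynamics is almost surely well defined, and there is
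$T=T(d,\beta,M)>0$ such that \eqref{boltz} has a unique solution $f$ on $[0,T]$
and, for every bounded continuous $\psi$,
\begin{equation}\label{concl}
\lim_{N\to\infty}\ \sup_{t\le T}\
\E\Big|\int\psi\,d\mu_N(t)-\iint\psi f(t)\Big|=0 .
\end{equation}
\end{Theorem}

\begin{Remark}
The theorem is false if $\alpha=d-1$ is allowed in (H3); see
Section~\ref{secpairs}.
\end{Remark}

\begin{Remark}
The time $T$ depends on the macroscopic bound (H2), and not on how concentrated
the individual densities $p_i$ are. This is what permits the application to
arbitrarily small noise in Section~\ref{secnoise}. We do not reach the long times
of \cite{DHM}.
\end{Remark}

\begin{Remark}
Independent displacements make a configuration of non-interacting points locally
Poisson \cite{Dobrushin,Stone}. Here this takes a time that tends to zero, but it
concerns only microscopic neighborhoods. The law of the whole system stays on a
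set of half the dimension of phase space, so the known theorems cannot be applied
at a later time either.

As in \cite{BGSS2,PSW}, we work with clusters of real trajectories. In
\cite{BGSS2} each collision between two clusters is parametrized by translating
one of them. We use a Galilean boost instead. The resulting bounds are not
uniform in the size of the cluster, and they fail for a vanishing fraction of the
spheres. So we do not sum a series at fixed $N$. We show that the spheres outside
our control cannot disturb many others.
\end{Remark}

Section~\ref{secapprox} states the two approximation results behind
Theorem~\ref{main}, and Section~\ref{secapp} gives applications. The proofs are
in Section~\ref{secproofs}, and Section~\ref{secfinal} lists some open questions.

\section{Poisson approximation of the collisions}\label{secapprox}

We work in the following setting. Lemma~\ref{reduce} shows that it involves no
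loss of generality.

\begin{Setup}[Main Setup]\label{setup}
Hypotheses (H1) and (H2) hold with $\beta=1$, and $T=c/M$ for a small constant
$c=c(d)$. Moreover:
\begin{itemize}
\item[(a)] The marks lie in an open set $\bA\subset\R^m\times\Z^d$. The function
$p$ is continuous, possibly unbounded, and each $p(a,\cdot)$ has support of
diameter at most one. There are compact sets $\bA_K\uparrow\bA$, with boundaries
that are null for the limiting law of the marks, such that $p$ is bounded and has
bounded support on $\bA_K\times\R^d$. The function $f_0(x,\cdot)$ is continuous
and at most a constant times $\rho(x)$.
\item[(b)] There are $\alpha'\in(d-1,d)$, $C_*<\infty$ and a set $\cR$ of
$N-o(N)$ labels such that, for every $s>0$, each closed ball of radius $s$
contains at most $1+C_*Ns^{\alpha'}$ of the points $x_i$, $i\in\cR$.
\end{itemize}
Put $\cR_K=\{i\in\cR:a_i\in\bA_K\}$. For a set $D$ of labels, the \emph{system
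without $D$} is the gas formed by the other spheres. In any such system, the
\emph{clusters} at time $t$ are the connected components of the graph of
collisions up to time $t$.

A set $B\subset\cR_K$ with $|B|\le K$ is a \emph{$K$-tree} if its spheres,
evolving alone on $[0,T]$, have exactly $|B|-1$ contacts, and these connect $B$
and take place after time $1/K$. This event depends only on the velocities in
$B$. A sphere is \emph{$K$-good} at time $t$ if its cluster at time $t$, and every
earlier cluster contained in that one, is a $K$-tree. Otherwise it is
\emph{$K$-bad}, and then it stays so. Let $Z_K^D$ be the sum of $1+|v_i|^2$ over
the spheres that are $K$-bad at time $T$ in the system without $D$.
\end{Setup}

\begin{Theorem}\label{bad}
In Setup~\ref{setup}, for every $J$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\ \sup_{|D|\le J}N^{-1}\E Z_K^D=0 .
\]
\end{Theorem}

To describe the limiting collision rate, let
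$\kappa=\int_{S^{d-1}}(e_1\cdot\omega)_-\,d\omega$.

\begin{Proposition}\label{limit}
In Setup~\ref{setup}, equation \eqref{boltz} has a solution $f$ on $[0,T]$ with
$f\le C(d)Me^{-|v|^2/2}$ for which
\[
L(t,x,v)=\kappa\int|v-v_*|f(t,x,v_*)\,dv_*
\]
is continuous on $(0,T]\times\R^{2d}$. Any two solutions $f,g$, with arbitrary
initial data, satisfy $\|f(t)-g(t)\|\le e^{C't}\|f(0)-g(0)\|$. Here
$\|h\|=\iint(1+|v|^2)|h|$, and $C'$ depends only on their pointwise Gaussian
bounds.
\end{Proposition}

A \emph{path} is a continuous piecewise linear map $[0,T]\to\R^d$. Two paths
$y,z$ \emph{meet} at time $s$ if $|y(s)-z(s)|\le\eps$. They have an \emph{entry}
at $s$ if $|y-z|=\eps$ and $(y-z)\cdot(\dot y-\dot z)<0$ there. For a finite
family $Y$ of deterministic paths, let $S_\eta(D,Y,t)$ be the probability that no
sphere of the system without $D$ has an entry with a path of $Y$ during
$(\eta,t]$. The paths of $Y$ do not act on the gas. We compare $S_\eta$ with the
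Poisson void probability
\[
S(Y,t)=\exp\Big(-\sum_{z\in Y}\int_0^tL(s,z(s),\dot z(s))\,ds\Big).
\]

Since a few bad spheres could be aimed at a given family, we average over boosts
$y^w(s)=y(s)+sw$. Write $Y^w=\{z^w:z\in Y\}$. Let $\cY_J$ consist of the families
of at most $J$ paths, each having at most $J$ pieces, $|z(0)|\le J$ and
$|\dot z|\le J$. Call $Y$ \emph{$J$-separated} if $|\dot z-\dot z'|\ge1/J$ almost
everywhere for distinct members $z,z'$.

\begin{Definition}
A \emph{probe} is a sequence of measures $\pi_N$ on triples $(D,Y,t)$, $t\le T$,
with the following two properties for some $J$. First, $\pi_N$-almost every $Y$
is a $J$-separated element of $\cY_J$. Second, the $(D,Y)$-marginal of $\pi_N$ is
dominated by the image of $m_N(dD,dY_0)\one_{|w|\le J}\,dw$ under
$(D,Y_0,w)\mapsto(D,Y_0^w)$, where $m_N$ is a measure of mass at most $J$ on
$\{|D|\le J\}\times\cY_J$.
\end{Definition}

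\begin{Theorem}\label{void}
In Setup~\ref{setup}, every probe satisfies
\[
\Err(\pi):=\limsup_{\eta\to0}\limsup_{N\to\infty}
\int|S_\eta(D,Y,t)-S(Y,t)|\,d\pi_N=0 .
\]
\end{Theorem}

\begin{Remark}
The function $S$ is multiplicative over the paths of $Y$. This is the form that
molecular chaos takes here.
\end{Remark}

\section{Applications}\label{secapp}

\subsection{Spheres started on a lattice}

Suppose that $|x_i-x_j|\ge cN^{-1/d}$ for $i\ne j$ and that
$N^{-1}\sum_i\delta_{x_i}$ converges weakly to a probability measure. A ball of
radius $s$ about $x_i$ contains $O(Ns^d)$ other points. Hence the limit has a
bounded density $\rho$, and (H3) holds for every $\alpha\in(d-1,d)$. Take
$a_i=x_i$ and any continuous family of densities with a uniform Gaussian bound.
Then Theorem~\ref{main} applies with $f_0(x,v)=\rho(x)p(x,v)$. In particular it
applies to the grid $k^{-1}\{1,\dots,k\}^d$, $N=k^d$.

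\subsection{A given microstate with small errors in the velocities}\label{secnoise}

Orban and Bellemans \cite{OB} observed numerically that small errors spoil the
anti-kinetic evolution that follows a reversal of velocities. The next result is
a rigorous statement of this kind. It makes no assumption on the correlations
between positions and velocities, or on how the microstate was produced.

\begin{Corollary}
Let $(x_i,a_i)_{i\le N}$ be deterministic positions and velocities of disjoint
spheres, satisfying {\rm(H3)}. Suppose that their empirical measure converges
weakly to a probability density $f_0$ satisfying {\rm(H2)}, and that
$N^{-1}\sum|a_i|^2\to\iint|v|^2f_0$. Start the gas with velocities
$v_i=a_i+\delta\zeta_i$, where the $\zeta_i$ are i.i.d.\ with a continuous density
$g$ supported in the unit ball. Then there is $T=T(d,\beta,M)>0$ such that
\eqref{boltz} has a unique solution $f$ on $[0,T]$ and, for bounded continuous
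$\psi$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\ \sup_{t\le T}\
\E\Big|\int\psi\,d\mu_N(t)-\iint\psi f(t)\Big|=0 .
\]
\end{Corollary}

\begin{proof}
Take $p(a,v)=\delta^{-d}g((v-a)/\delta)$ with $\delta\le1$. Then (H1) holds for a
mollification $f_0^\delta$ of $f_0$ in $v$. Since $|v|^2/2\le|a|^2+1$ when
$|v-a|\le1$, (H2) holds for $f_0^\delta$ with constants $\beta/2$ and $e^\beta M$,
and with a uniformly bounded integral. So Theorem~\ref{main} gives convergence to
a solution $f^\delta$ on an interval independent of $\delta$. The Gaussian bounds
on $f^\delta$ are uniform, by Proposition~\ref{limit} and \eqref{b3} below, and
$\|f_0^\delta-f_0\|\to0$. By the stability estimate, $f^\delta(t)$ is Cauchy for
$\|\cdot\|$, uniformly in $t$. The Gaussian bounds allow passage to the limit in
\eqref{boltz}, so the limit is the solution with datum $f_0$.
\end{proof}

\subsection{Spheres placed in close pairs}\label{secpairs}

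We show that $\alpha=d-1$ is not enough. Let $N=2k^d$. For each
$c\in k^{-1}\{1,\dots,k\}^d$ put one sphere at $c-\eps e_1$ with mark $a$ and one
at $c+\eps e_1$ with mark $-a$. Here $a$ is a unit vector at angle
$\arcsin 8^{-1/2}$ to $e_1$. Let $v_i=a_i+\delta\zeta_i$ as above, with $\delta$
small and fixed. Then (H1) and (H2) hold. So does the bound in (H3) with
$\alpha=d-1$, because the close pairs contribute $N^{-1}(2\eps)^{1-d}=2^{1-d}$.

For $\delta=0$ each pair collides before time $\eps$ with impact parameter
$\eps/\sqrt2$, and the outgoing velocities are orthogonal to $a$. For small
$\delta$ the collision still occurs and they are nearly orthogonal to $a$. No
other collision occurs by then, since $\eps\ll1/k$. Thus
$\psi=\min(1,(v\cdot a)^2)$ has integral close to $0$ under $\mu_N(\eps)$, while
$\iint\psi f(\eps)\to\iint\psi f_0$, which is close to $1$. So \eqref{concl}
fails.

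\section{Proofs}\label{secproofs}

Constants $C$ depend only on $d$. Constants $C_K$ and $C_J$ may also depend on the
data, on their index and on the probe under discussion, but not on $N$.

\subsection{Preliminaries}

The flow is known to exist for almost every point of phase space
\cite{Alexander}. We need a version with the positions fixed.

\begin{Lemma}\label{flow}
For fixed positions at mutual distances greater than $\eps$, and for almost every
vector $V$ of velocities, there are finitely many collisions. They are binary,
non-tangential and occur at distinct times.
\end{Lemma}

\begin{proof}
View the gas as a billiard particle $X(t)\in\R^{dN}$ outside the convex cylinders
$\{|x_i-x_j|\le\eps\}$. Consider an open set of $V$ on which the first $k\ge0$
collisions are as stated and involve given pairs. Let $\Theta(V,t)$ be the motion
continued freely after the $k$th collision. Take a variation with $\delta X(0)=0$
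and $\delta V(0)\neq0$. The product $\delta X\cdot\delta V$ has derivative
$|\delta V|^2$ in free flight, and it does not decrease at a reflection from a
convex obstacle \cite{SC}. Hence $\delta X(t)\ne0$ for $t>0$, and $\Theta$ is a
submersion.

The preimage under $\Theta$ of the intersection of two cylinder boundaries
therefore has codimension two, and projects to a null set of $V$. The preimage of
one boundary is a hypersurface, and tangential contacts are the critical points
of its projection to $V$. By Sard's theorem they too give a null set. So
collision $k+1$, if it exists, is almost surely as stated. Finally, the number of
such collisions is bounded in terms of $N$ \cite{BFK}.
\end{proof}

\begin{Lemma}\label{reduce}
It suffices to prove Theorem~\ref{main} in Setup~\ref{setup}.
\end{Lemma}

\begin{proof}
A change of the unit of time gives $\beta=1$. By (H1), the averaged law of the
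$v_i$ converges together with its second moment. Hence $|v_i|^2$ is uniformly
integrable when $i$ is chosen uniformly.

For (a), take a continuous, locally finite partition of unity
$(\psi_k)_{k\in\Z^d}$ on $\R^d$ whose supports have diameter at most one. Given
$v_i$, choose $k_i=k$ with probability $\psi_k(v_i)$. Conditionally on the $k_i$,
the velocities are independent with densities
$p(a_i,v)\psi_{k_i}(v)/c(a_i,k_i)$, where $c(a,k)=\int p(a,v)\psi_k(v)\,dv$. Use
$(a_i,k_i)$ as the new marks, with $\bA=\{c>0\}$ and
$\bA_K=\{|a|+|k|+1/c\le R_K\}$ for suitable $R_K\uparrow\infty$. By the weak law
of large numbers, (H1) holds in probability for the new marks, with the same
$f_0$. It holds almost surely along a subsequence of any subsequence, and the
conditional version of \eqref{concl} implies \eqref{concl} by dominated
convergence. The stated properties of $f_0$ hold because the original $p$ is
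bounded and continuous.

For (b), fix $d-1<\alpha'<\min(\alpha,d)$. Since $\rho$ is a bounded density, the
empirical measure of the positions converges to it uniformly over balls, with
error $r_N^d\to0$, say. This gives (b) for $s\ge r_N/4$, for any $\cR$. Let
$n_i(s)$ be the number of $j\ne i$ with $|x_i-x_j|\le s$. By (H3),
$\sum_in_i(s)=O(N^2s^\alpha)$. Discard $i$ if $n_i(s)>Ns^{\alpha'}$ for some
dyadic $s\le r_N$. This discards $O(Nr_N^{\alpha-\alpha'})$ labels. The others
satisfy (b) for $s<r_N/4$, because a ball of radius $s$ containing $x_i$ lies in
the ball of radius $2s$ about $x_i$.
\end{proof}

From now on we work in Setup~\ref{setup}. By (b), the points with labels in $\cR$
are at mutual distances at least $\delta_N=(C_*N)^{-1/\alpha'}$, and
$\delta_N/\eps\to\infty$. Put
\[
\sigma=\sqrt{\eps\delta_N},\qquad\chi_N=(\eps/\sigma)^{d-1}\to0 .
\]
For large $N$, paths of speed at most $C_K$ that start from two such points
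cannot meet before time $\sigma$.

\subsection{Collision trees}

Let $y,z$ be paths. The equation $y^w(s)-z(s)=\eps\omega$ determines
$w=w(s,\omega)$. With $u=\dot y(s)+w-\dot z(s)$ we have $\partial_sw=-u/s$ and
$\partial_\omega w=\eps/s$. The area formula gives, for $g\ge0$,
\begin{equation}\label{boost}
\int\sum_{\text{entries $s$ of $y^w$ with $z$}}g(w,s)\,dw
=\frac1N\int_0^T\!\!\int g(w(s,\omega),s)\,\frac{(u\cdot\omega)_-}{s^d}\,
d\omega\,ds .
\end{equation}
Tangential contacts, and contacts at a prescribed time, occur only for a null set
of $w$. Thus, for almost every $w$, paths that start apart can first meet only at
an entry.

Let $B$ be a set of $n$ labels. A \emph{history} on $B$ is a sequence
$h=(i_k,j_k,t_k,\omega_k)_{k<n}$, where the pairs $i_k<j_k$ form a spanning tree
of $B$, $0<t_1<\dots<t_{n-1}<T$ and $\omega_k\in S^{d-1}$. We write $\int dh$ for
the sum over pairs and the integral over times and directions. Put $t_*=t_{n-1}$.
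If $n=1$, then $t_*=0$ and any lower bound on $t_1$ counts as satisfied.

Given initial positions $X$ and velocities $V$, a history defines a family of
paths $\gamma=(y_l)_{l\in B}$. At time $t_k$ we apply \eqref{rule} with $\omega_k$
to the pair $i_k,j_k$, wherever they are. Let $u_k$ be their relative velocity
just before, and put
\[
b=\prod_{k<n}(u_k\cdot\omega_k)_-,\qquad W(B)=n+|V|^2 .
\]
The history is \emph{realized} if $b>0$ and
\begin{equation}\label{con1}
y_{i_k}(t_k)-y_{j_k}(t_k)=\eps\omega_k,\qquad k<n .
\end{equation}
It is \emph{clean} if, in addition, the paths have no other meetings in $[0,T]$.
A clean history describes the motion $\gamma_B$ of $B$ alone. So, up to null
sets, $B\subset\cR_K$ with $n\le K$ is a $K$-tree exactly when it has a clean
history with $t_1>1/K$, and that history is unique.

We also choose a \emph{root} $i\in B$ and impose, for $0<s\le T$ and $\xi\in\R^d$,
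\begin{equation}\label{con2}
y_i(s)=\xi .
\end{equation}
The proof below shows that \eqref{con1} and \eqref{con2} determine $V$ from $X$.
With this $V$, and for a function $\varphi\ge0$ of $(X,V,h,i,s)$, define
\[
q_B[\varphi](s,\xi)=N^{1-n}\sum_{i\in B}\int
\frac{b\,\varphi\,\prod_{l\in B}p_l(v_l)}{(t_1\cdots t_{n-1}s)^d}\,dh .
\]

\begin{Lemma}\label{exact}
Let $\sum_h$ run over the realized histories. For every $s\in(0,T]$ and every
path $z$,
\begin{align}
\E\sum_h\sum_{i}\varphi&=\int q_B[\varphi](s,\xi)\,d\xi,\label{ex1}\\
\E\sum_h\sum_i\sum_{\substack{\text{\rm entries $s$ of}\\ \text{\rm $y_i$ with $z$}}}\varphi
&=\frac1N\int_0^T\!\!\int q_B\big[((\dot y_i(s)-\dot z(s))\cdot\omega)_-\,\varphi\big]
(s,z(s)+\eps\omega)\,d\omega\,ds,\label{ex2}\\
\E\Big[\sum_h\varphi\,\Big|\,v_i\Big]&=N^{1-n}\int
\frac{b\,\varphi\,\prod_{l\ne i}p_l(v_l)}{(t_1\cdots t_{n-1})^d}\,dh,\label{ex3}
\end{align}
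where in \eqref{ex3} the vector $V$ is determined by $v_i$ and \eqref{con1}.
Moreover, the set of differences $(v_l-v_i)_{l\ne i}$ for which $B$ can be a
$K$-tree has Lebesgue measure at most $C_KN^{1-n}$. In particular
\begin{equation}\label{crude}
\pr(B\text{ is a $K$-tree}\mid v_i)\le C_KN^{1-n}.
\end{equation}
\end{Lemma}

\begin{proof}
Fix the pairs. Use the coordinates $w_k=v_{i_k}-v_{j_k}$ for $k<n$ and $w_n=v_i$,
all formed from the initial velocities. This change of variables has determinant
$\pm1$. The rule \eqref{rule} commutes with boosts, so for $t_{k-1}<t\le t_k$,
\[
y_{i_k}(t)-y_{j_k}(t)=tw_k+z_k(t),
\]
where $z_k$ depends only on $X$ and on $(w_l,t_l,\omega_l)_{l<k}$. Likewise
$y_i(s)-sw_n$ does not depend on $w_n$. The constraints are therefore triangular
in $w_1,\dots,w_n$. Integrate first over $w_n$, using the substitution
$\xi=y_i(s)$ for \eqref{ex1} and formula \eqref{boost} for \eqref{ex2}; for
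\eqref{ex3} keep $w_n$ fixed. Then apply \eqref{boost} to $w_{n-1},\dots,w_1$ in
turn. The last assertion is \eqref{ex3} with the densities replaced by indicators
of a ball.
\end{proof}

Now take $\eps=0$ and $B=\{1,\dots,n\}$. Since $y_l(t)-x_l$ is linear in $V$ and
independent of $X$, equations \eqref{con1} and \eqref{con2} also determine $X$
from $V$. Their Jacobian in $X$ is $1$, and in $V$ it is $(t_1\cdots t_{n-1}s)^d$.
Hence
\begin{equation}\label{swap}
dX=(t_1\cdots t_{n-1}s)^d\,dV .
\end{equation}
Define
\[
q_n[\varphi](s,\xi)=\frac1{n!}\sum_{i=1}^n\iint b\,\varphi\prod_lf_0(x_l,v_l)\,dV\,dh,
\qquad
\nu_n[\varphi]=\frac1{n!}\iiint b\,\varphi\prod_lf_0(x_l,v_l)\,dx_1\,dV\,dh,
\]
where in $\nu_n$ the positions are determined by $x_1$ and \eqref{con1}. Then
$\nu_n[\sum_i\varphi]=\int q_n[\varphi](s,\xi)\,d\xi$. Let $q_n^K$ and $\nu_n^K$
be the same expressions with $f_0$ replaced by
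$f_0^K(x,v)=\rho(x)\int_{\bA_K}p(a,v)\,\Pi_x(da)$. Note that $f_0^K\uparrow f_0$.

The next estimates are of the kind used in \cite{Lanford,BGSS2}. We need them
only for the limiting objects.

\begin{Lemma}\label{tree}
Put $\vartheta=CMT$ for a suitable $C$. For all $s,\xi,\eta$ and $\psi\ge0$,
\begin{gather}
q_n[e^{|V|^2/2}]\le CM\vartheta^{n-1},\qquad
q_n[e^{|V|^2/2}\one_{t_1\le\eta}]\le CM\vartheta^{n-1}n\eta/T,\label{b1}\\
q_n[\one_{t_*<s}\,\psi(\dot y_i(s))]\le CM\vartheta^{n-1}\int\psi(v)e^{-|v|^2/2}\,dv,
\label{b2}\\
\nu_n[e^{|V|^2/2}]\le\vartheta^{n-1}\iint e^{|v|^2}f_0 .\label{b3}
\end{gather}
For fixed $(x_1,v_1)$,
\begin{equation}\label{b4}
\frac1{(n-1)!}\iint b\,e^{|V|^2/16}\prod_{l\ge2}f_0(x_l,v_l)\,dv_2\cdots dv_n\,dh
\le\vartheta^{n-1}e^{|v_1|^2/8}.
\end{equation}
\end{Lemma}

\begin{proof}
By conservation of energy, $\sum_{l<j}|\dot y_l-\dot y_j|\le n^{3/2}|V|$ at all
times. Summing over the collisions from the last to the first gives
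\[
\int b\,dh\le\frac{(\kappa n^{3/2}|V|T)^{n-1}}{(n-1)!}
\le(n-1)!\,(CT)^{n-1}e^{|V|^2/16}.
\]
The restriction $t_1\le\eta$ multiplies the volume of the set of times by at most
$n\eta/T$. Now use $f_0\le Me^{-|v|^2}$, keeping the factor $f_0(x_1,v_1)$ in the
case of \eqref{b3}. For \eqref{b2}, first change variables to the velocities at
time $s$, which is an orthogonal map. Since \eqref{rule} preserves
$|u_k\cdot\omega_k|$, we can then sum over the collisions from the first to the
last.
\end{proof}

In the next lemma, sums run over the $n$-element subsets $B$ of
$\cR_K\setminus D_N$, where $|D_N|$ is bounded.

\begin{Lemma}\label{conv}
Fix $n$ and $K$, and let $(s_N,\xi_N)\to(s,\xi)$ with $s>0$. Let the functions
$\varphi_N$ vanish for $t_1\le1/K$ and be uniformly bounded for bounded $V$.
Suppose that, for almost every $(V,h)$ with $b>0$ and the corresponding $X$, we
have $\varphi_N(X_N,V_N,h,i,s_N)\to\varphi(X,V,h,i,s)$ whenever
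$(X_N,V_N)\to(X,V)$ satisfy \eqref{con1} and \eqref{con2} with parameters
$(\eps,s_N,\xi_N)$. Then
\[
N^{-1}\sum_Bq_B[\varphi_N](s_N,\xi_N)\to q_n^K[\varphi](s,\xi).
\]
The limit is unchanged if $\varphi_N$ is multiplied by the indicator that $h$ is
clean. If instead $|\xi_N|\to\infty$, the limit is zero. If $\varphi_N$ does not
depend on $(i,s)$ and the hypothesis holds at $(T,\xi)$ for all $\xi$, then
$N^{-1}\sum_B\E\sum_h\varphi_N\to\nu_n^K[\varphi]$.
\end{Lemma}

\begin{proof}
Up to $o(1)$, the left side is $1/n!$ times the integral of a bounded function
against the product of $dh$ and the $n$th power of the empirical measure in (H1).
The solution $V$ of the constraints is continuous in $(X,\eps,s,\xi)$. By
\eqref{swap}, null sets of $V$ correspond to null sets of $X$. The extended
continuous mapping theorem therefore applies. Integrating out the marks and using
\eqref{swap} gives $q_n^K[\varphi]$. Only positions within distance $C_K$ of
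$\xi_N$ contribute. So the last two assertions follow from tightness of the
positions, \eqref{ex1} and dominated convergence.

It remains to treat cleanness. We claim that at $\eps=0$, for almost every
$(V,h)$, two paths coincide only at the prescribed collisions. We argue by
induction on $n$. The last collision joins two sets $B'\ni i'$ and $B''\ni j'$,
for each of which the claim holds. First omit the deflection at $t_*$. Boost
$B''$ by $w$ while keeping its positions at time $t_*$ fixed, which adds
$(t-t_*)w$ to its paths. A coincidence between $B'$ and $B''$ at a time
$t\ne t_*$ confines $w$ to countably many Lipschitz curves, a null set because
$d\ge2$. A further coincidence at $t_*$ requires
$y_l(t_*)-y_{i'}(t_*)=y_j(t_*)-y_{j'}(t_*)$ for some $l\in B'$ and $j\in B''$ with
$(l,j)\ne(i',j')$. By the induction hypothesis this is a nontrivial linear
equation in $V$.

Now restore the deflection. The paths $i'$ and $j'$ move apart. One of them can
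reach a third path only if its new velocity lies on one of finitely many lines.
As $\omega_{n-1}$ varies, that velocity ranges over a sphere, which each line
cuts in at most two points. This excludes a null set of $\omega_{n-1}$ and proves
the claim.

Fix such $(V,h)$ with $b>0$. The approximating paths converge uniformly, so for
large $N$ they can meet only near a prescribed collision. There the two paths are
linear on each side of $t_k$, and $u_k\cdot\omega_k<0$. Hence their distance
exceeds $\eps$ except at $t_k$.
\end{proof}

\begin{Lemma}\label{flux}
There is $C_0=C_0(d)$ such that the following holds with $\theta=2C_0MT$. For
every large $K$ and all large $N$ there is a function $\lambda_N\ge0$ with
\[
\lambda_N=C_0M\ \text{on }[1/K,T],\qquad
\int_\sigma^{1/K}\lambda_N\le\frac{1+C_0M}K,\qquad
\int_\sigma^T\lambda_N\le\theta,
\]
such that, for every path $z$ and every function $g\ge0$ on $(\sigma,T]$,
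\begin{equation}\label{F}
\sum_B\E\Big[\one_{B\text{ \rm is a $K$-tree}}\;e^{4|B|+|V|^2/4}
\sum_{\substack{\text{\rm entries $s>\sigma$}\\ \text{\rm of $\gamma_B$ with $z$}}}g(s)\Big]
\le\int_\sigma^Tg\,\lambda_N\,(1+|\dot z|)\,ds .
\end{equation}
Moreover, for $i\in\cR_K$ and every $v$ in the support of $p_i$,
\begin{equation}\label{R}
\sum_{B\ni i}\E\big[\one_{B\text{ \rm is a $K$-tree}}\;e^{4|B|+|V|^2/16}\big]
\le Ce^{|v|^2/4}.
\end{equation}
\end{Lemma}

\begin{proof}
Choose $c$ in Setup~\ref{setup} so that $e^4\vartheta\le1/2$. By \eqref{ex2},
\eqref{F} holds as soon as $\lambda_N(s)$ is at least
\[
C\sup_\xi N^{-1}\sum_{B\subset\cR_K,\ |B|\le K}e^{4|B|}
q_B[e^{|V|^2/2}\one_{t_1>1/K}](s,\xi).
\]
The root must start within distance $C_Ks$ of $\xi$. By Setup~\ref{setup}(b), the
expression is therefore at most $C_K(N^{-1}s^{-d}+s^{\alpha'-d})$. Since
$\alpha'>d-1$ and $\chi_N\to0$, we can choose $\eta_K\le1/K$ so that this bound
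has integral at most $1/K$ over $(\sigma,\eta_K)$ for large $N$. On $[\eta_K,T]$
the expression is at most $C_0M$ for large $N$. This follows from \eqref{b1} and
Lemma~\ref{conv}, applied along arbitrary sequences $(s_N,\xi_N)$. These two
bounds define $\lambda_N$.

For \eqref{R}, start from \eqref{ex3}. Take any sequence of labels $i$ and
velocities $v_i$ along which $v_i$ converges and $x_i$ converges or tends to
infinity. Pass to the limit in the other $n-1$ labels as in Lemma~\ref{conv}. The
analog of \eqref{swap} for these labels has the factor $(t_1\cdots t_{n-1})^d$, so
the limit is bounded by \eqref{b4}. Hence, for large $N$, the sum in \eqref{R}
conditioned on $v_i$ is at most $Ce^{|v_i|^2/8}$. Finally $|v_i|\le|v|+1$.
\end{proof}

\subsection{The limiting equation}

The decomposition at the last collision used below appears in \cite{PSW,BGSS2}.

\begin{proof}[Proof of Proposition~\ref{limit}]
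Consider continuous functions $L\ge0$ on $(0,T]\times\R^{2d}$ with finite norm
$\sup|L|/(1+|v|)$, and define $S=S_L$ from $L$ as in Section~\ref{secapprox}. Put
\[
\cT L(s,\xi,v)=\sum_{n\ge1}q_n\big[\kappa|v-\dot y_i(s)|\,\one_{t_*<s}\,
S_L(\gamma,s)\big](s,\xi).
\]
Let $\cT_KL$ be the same sum with $q_n^K$ in place of $q_n$, restricted to
$n\le K$ and $t_1>1/K$.

By \eqref{b1}, $\cT L\le CM(1+|v|)$, and large $n$, large $|V|$ and small $t_1$
contribute uniformly little. After cutting these off, write the integral in the
variable $X$. For almost every $(X,h)$ the integrand is continuous at a given
$(s,\xi,v)$, and it is locally dominated by a constant times $\prod\rho(x_l)$. So
$\cT L$ is continuous, and so is $\cT_KL$. Also, $|S_L-S_{L'}|$ is at most $2TW$
times the norm of $L-L'$. By \eqref{b1}, $\cT$ is a contraction if $MT$ is small.
Let $L$ be its fixed point, and define $f$ by
\[
\int\psi(v)f(s,\xi,v)\,dv
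=\sum_nq_n[\psi(\dot y_i(s))\one_{t_*<s}S(\gamma,s)](s,\xi).
\]
By \eqref{b2} and \eqref{b3}, this density exists and has the required Gaussian
bounds. The identity $L=\cT L$ is the formula for $L$ in the statement.

Let $\psi\in C_c^1(\R^{2d})$ and $\Psi_t=\sum_l\psi(y_l(t),\dot y_l(t))$. Then
\begin{equation}\label{rep}
\iint\psi f(t)=\sum_n\nu_n[\one_{t_*<t}\,S(\gamma,t)\Psi_t].
\end{equation}
For $t>t_*$,
\[
S(\gamma,t)\Psi_t=S(\gamma,t_*)\Psi_{t_*+}
+\int_{t_*}^tS(\gamma,s)\Big(\sum_l\dot y_l\cdot\nabla_x\psi(y_l,\dot y_l)
-\Psi_s\sum_lL(s,y_l,\dot y_l)\Big)ds .
\]
Insert this in \eqref{rep}; all sums converge absolutely by Lemma~\ref{tree}. The
gradient term gives $\int_0^t\iint f\,v\cdot\nabla_x\psi$. The first term gives
$\iint\psi f_0$ for $n=1$.

For $n\ge2$, removing the last collision, at time $s$ and place $\xi$, leaves two
histories that end before $s$ and are rooted at $(s,\xi)$. Call their root
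velocities $v$ and $v_*$. Under this decomposition $\sum_{n\ge2}\nu_n$ becomes
\[
\tfrac12\,((v-v_*)\cdot\omega)_-\;q\otimes q\;d\omega\,d\xi\,ds,
\qquad q=\sum_nq_n[\one_{t_*<s}\,\cdot\,](s,\xi).
\]
The weight $S$ factorizes. The quantity $\Psi_{s+}$ is the sum of $\Psi_s$ over
the two parts, plus $\psi'+\psi_*'-\psi-\psi_*$. Since $L=\cT L$, the first of
these contributions cancels the term containing $L$ above. What remains is
\[
\frac12\int_0^t\!\!\int((v-v_*)\cdot\omega)_-\,ff_*\,
(\psi'+\psi_*'-\psi-\psi_*)\,d\omega\,dv\,dv_*\,d\xi\,ds .
\]
So $f$ is a weak solution of \eqref{boltz}.

Stability follows from the classical weighted $L^1$ estimate (cf.\
\cite{DiBlasio}). For solutions in our sense the collision term is integrable
with any polynomial weight, so the equation holds along characteristics. Test the
equation for $f-g$ against $(1+|v|^2)\operatorname{sgn}(f-g)$ and use
conservation of energy in \eqref{rule}. This gives
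\[
\frac d{dt}\|f-g\|\le\kappa\iiint|f-g|\,(f_*+g_*)(1+|v_*|^2)|v-v_*|\,dv_*\,dv\,dx
\le C'\|f-g\| .\qedhere
\]
\end{proof}

\subsection{Bad spheres}

We use two standard inequalities for events determined by independent
coordinates. The first is the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}.
Suppose that $E_B$ depends on the coordinates in $B$ and that
$\pr(E_B)\le x_B\prod_{B'\cap B\ne\emptyset}(1-x_{B'})$ with $0\le x_B<1$. Then
none of the $E_B$ occurs with probability at least $\prod_B(1-x_B)$. The second is
the van den Berg--Kesten--Reimer inequality \cite{Reimer}, in the form for several
events and continuous coordinates \cite{AGH}. The probability that $k$ events
occur and are certified by pairwise disjoint sets of coordinates is at most the
product of their probabilities.

\begin{proof}[Proof of Theorem~\ref{bad}]
All estimates below are uniform over $|D|\le J$, so we omit $D$ and speak of the
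\emph{full system}. Fix a large $K$, drop it from the words good and bad, and
write $Z=Z_K^D$. The bad spheres at time $s$ form a union of clusters. By
conservation of energy,
\begin{equation}\label{speed}
\sum_{j\text{ bad at }s}(1+|\dot y_j(s)|)\le2Z .
\end{equation}
A sphere becomes bad in one of three ways: its label is not in $\cR_K$; two good
clusters merge into a set that is not a $K$-tree; or its cluster is good and is
hit by a bad sphere. Write $Z=Z_1+Z_2+Z_3$ accordingly. We proceed in four steps.

\medskip\noindent(i) \emph{The first two terms.} By uniform integrability,
$\limsup_N\E Z_1/N\to0$ as $K\to\infty$. A merger of good clusters before time
$1/K$ involves two single spheres and occurs after $\sigma$. Apply \eqref{F} with
$z$ the free path of one of them, and sum over that sphere. These mergers
contribute $O(N/K)$ to $\E Z_2$, with a constant independent of $K$. Any later
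merger counted in $Z_2$ produces a realized history with $t_1>1/K$ on $n\le2K$
labels, and either $n>K$ or the history is not clean. By Lemma~\ref{conv}, these
contribute at most $N\sum_{n>K}\nu_n[W]+o(N)$. So, by \eqref{b3},
\begin{equation}\label{sources}
\lim_{K\to\infty}\limsup_{N\to\infty}\E(Z_1+Z_2)/N=0 .
\end{equation}

The difficulty with $Z_3$ is that a set $A$ is independent only of the system
without $A$, whereas summing over $A$ in \eqref{F} requires the same paths $z$
for all $A$. Steps (ii) and (iii) compare these systems with the full one.

\medskip\noindent(ii) \emph{A free sphere can avoid the good spheres.} Fix
$A\subset\cR_K$ with $|A|\le K$, and $i\in A$. A \emph{test path} is
$s\mapsto x_i+sv$, where $v$ has density $p_i$ and is independent of everything
else. Let $r_i$ be the maximum of $1+|v|$ on the support of $p_i$, and put
$\ell_i=e^{-3\theta r_i}$. Let $G_i$ be the conditional probability, given the
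system without $A$, that a test path meets a sphere of that system while the
sphere is good. We claim that, uniformly in $A$ and $i$,
\begin{equation}\label{G}
\pr(G_i>1-\ell_i/2)\to0 .
\end{equation}

For $B$ disjoint from $A$, let $E_{v,B}$ be the event that $B$ is a $K$-tree and
$\gamma_B$ meets the test path of velocity $v$. For fixed $v$, \eqref{F} gives
$\sum_B\pr(E_{v,B})\le\theta r_i$. The last part of Lemma~\ref{exact} and
\eqref{boost} give $\pr(E_{v,B})\le C_KN^{1-|B|}\chi_N$. Hence
$\sum_{B\ni j}\pr(E_{v,B})\le C_K\chi_N$ for each $j$. For large $N$ the local
lemma applies with $x_B=2\pr(E_{v,B})$, and yields
\[
\pr\Big(\bigcup_BE_{v,B}\Big)\le1-\ell_i .
\]

Now $\E G_i^k$ is the probability that each of $k$ independent test paths meets a
good sphere. Each such meeting supplies a cluster $B$ for which $E_{v,B}$ occurs.
Two clusters of one system, even at different times, are disjoint or nested. By
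the van den Berg--Kesten--Reimer inequality, the case of $k$ pairwise disjoint
clusters has probability at most $(1-\ell_i)^k$. For the other case put
$H(B)=\int\one_{E_{v,B}}p_i(v)\,dv$. By \eqref{boost}, $H(B)\le C_K\chi_N$. The
probability of a nested pair is therefore at most
\[
k^2\,\E\sum_{B\subset B'}H(B)H(B')\le k^2C_K\chi_N\,\theta r_i\to0 .
\]
Thus $\E G_i^k\le(1-\ell_i)^k+o(1)$. Since $\ell_i\ge1/C_K$, Markov's inequality
with $k$ large proves \eqref{G}.

\medskip\noindent(iii) \emph{Putting $A$ back.} Let $\cG$ be the event that
$G_i\le1-\ell_i/2$ for all $i\in A$. Let $F_i(t)$ be the conditional probability,
given the system without $A$, that a test path from $x_i$ has an entry in $(0,t]$
with a sphere of that system which is bad at that time. It is nondecreasing and
vanishes near $t=0$, and it is continuous by \eqref{boost}. Let $\tau$ be the
first time at which $F_i=\ell_i/4$ for some $i\in A$, and $\tau=T$ if there is
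none.

Condition on the system without $A$, and suppose that $\cG$ holds. The free paths
of the spheres $i\in A$ avoid that system up to time $\tau$ independently, each
with probability at least $\ell_i/4$. They meet one another with probability at
most $C_K\chi_N$. So for large $N$, with conditional probability at least
$1/\Gamma_A$, where
\[
\Gamma_A=2\prod_{i\in A}(4/\ell_i),
\]
no sphere of $A$ collides in the full system up to time $\tau$. On this event the
other spheres have the same paths, and the same status, in both systems up to
time $\tau$.

Take an independent copy of the velocities in $A$. Let $I_A(t)$ be the
expectation, over that copy, of $W(A)\one_{A\text{ is a $K$-tree}}$ times the
number of entries in $(\sigma,t]$ of $\gamma_A$ with bad spheres of the system
without $A$. Define $I_A^*$ and $F_i^*$ like $I_A(T)$ and $F_i(T)$, but using the
bad spheres of the full system, other than $i$ in the case of $F_i^*$. The
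previous paragraph gives
\begin{equation}\label{switch}
\E[\one_\cG I_A(\tau)]\le\Gamma_A\,\E I_A^*,\qquad
\E[\one_\cG F_i(\tau)]\le\Gamma_A\,\E F_i^* .
\end{equation}
Since $r_i\le2+|v_i|$, for $\theta\le1/200$ we also have
\begin{equation}\label{cost}
\Gamma_A^2\,W(A)\le Ce^{4|A|+|V|^2/16}.
\end{equation}

\medskip\noindent(iv) \emph{Summation.} Let $\Xi$ be the set of $i\in\cR$ such
that the center of some other sphere of the full system comes within $\delta_N/3$
of $x_i$ by time $\sigma$. Moving from one of these balls to another takes a
distance of at least $\delta_N/3$. Hence
\[
|\Xi|\le N-|\cR|+\frac{3\sigma}{\delta_N}\sum_j(1+|v_j|^2),
\qquad\text{so}\qquad\E|\Xi|=o(N).
\]
Hits up to time $\sigma$ contribute at most $C_K|\Xi|$ to $Z_3$.

Suppose that a good cluster $A$ is hit by a bad sphere at a later time. Until
then the other spheres move, and become bad, as in the system without $A$. Put
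$e_A=\E[W(A)\one_{A\text{ is a $K$-tree}}]$. Either $\cG$ fails, or it holds and
the hit occurs by time $\tau$, or it holds and $\tau<T$. In the last case
$\sum_{i\in A}4F_i(\tau)/\ell_i\ge1$. So the expected contribution of $A$ is at
most
\[
e_A\pr(\cG^c)+\E[\one_\cG I_A(\tau)]
+e_A\sum_{i\in A}\frac4{\ell_i}\E[\one_\cG F_i(\tau)] .
\]
By \eqref{crude}, $\sum_Ae_A\le C_KN$. Using \eqref{G} and \eqref{switch}, we get
\[
\E Z_3\le o(N)+\E\sum_A\Gamma_AI_A^*+\E\sum_{i\in\cR_K}c_iF_i^*,
\qquad c_i=\sum_{A\ni i}\Gamma_A^2e_A .
\]

Both sums now refer to the full system. Apply \eqref{F} to the path of each of
its spheres, with $g$ the indicator of the times at which that sphere is bad. By
\eqref{cost} and \eqref{speed}, $\sum_A\Gamma_AI_A^*\le C\theta Z$. By
\eqref{cost} and \eqref{R}, $c_i\le Ce^{|v|^2/4}$ on the support of $p_i$. A test
path from $x_i$ has no entry with a sphere $j\ne i$ up to time $\sigma$ unless
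$i\in\Xi$. So the terms of \eqref{F} with $|B|=1$ give
$\sum_ic_iF_i^*\le C_K|\Xi|+C\theta Z$. Altogether,
\[
\E Z_3\le o(N)+C\theta\,\E Z,
\]
where $C$ depends only on $d$. Choose $c$ in Setup~\ref{setup} so that
$C\theta\le1/2$. The theorem then follows from \eqref{sources}.
\end{proof}

\begin{Lemma}\label{early}
For fixed $J$ and $K$,
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\sup_{|D|\le J}\frac1N
\sum_{B\cap D=\emptyset}\pr\left(
\begin{array}{c}B\text{ is a $K$-tree, and $\gamma_B$ meets the}\\
\text{system without $D\cup B$ by time $\eta$}\end{array}\right)=0 .
\]
\end{Lemma}

\begin{proof}
For $\eta<1/K$ the paths of a $K$-tree are free up to time $\eta$. By
\eqref{crude}, the probability is at most $C_KN^{1-|B|}$ times the sum over
$i\in B$ of the probability that $i$ collides by time $\eta$ in the system without
$D\cup(B\setminus\{i\})$. A sphere that does so is $K'$-bad for
$K'=\lfloor1/\eta\rfloor$. Sum first over $i$, with $B\setminus\{i\}$ fixed. The
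normalized sum is then at most $C_K\sup_{|D'|\le J+K}\E Z_{K'}^{D'}/N$, and
Theorem~\ref{bad} applies.
\end{proof}

\subsection{Void probabilities and the main theorem}

\begin{proof}[Proof of Theorem~\ref{void}]
We show that $S$ and $S_\eta$ nearly satisfy the same recursion, and then iterate
it. Define a kernel on triples by
\[
R_Kg(D,Y,t)=\sum_{B\cap D=\emptyset}\E\Big[\one_{B\text{ is a $K$-tree}}
\sum_sg(D\cup B,Y\cup\gamma_B,s)\Big].
\]
The inner sum runs over all entries of a path of $\gamma_B$ with a path of $Y$ at
times $s$ such that $\max(1/K,t_*)<s\le t$. Let $J$ be the constant of the probe.
Terms $o(1)$ are uniform over $|D|\le J$, $t\le T$ and $J$-separated $Y\in\cY_J$.
These families form a compact set. So it is enough to prove limits along
sequences $Y_N\to Y$ in which the paths converge uniformly and their break times
and velocities converge.

\medskip\noindent(i) \emph{The recursion for $S$.} By \eqref{ex2},
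Lemma~\ref{conv} and dominated convergence in $(s,\omega)$,
\begin{align*}
R_KS&=\sum_{z\in Y}\int_0^t\one_{s>1/K}\,\cT_KL(s,z,\dot z)\,S(Y,s)\,ds+o(1),\\
R_K1&=\sum_{z\in Y}\int_0^t\one_{s>1/K}\,\cT_K0(s,z,\dot z)\,ds+o(1).
\end{align*}
By Dini's theorem, $\cT_K0\uparrow\cT0$ locally uniformly for $s>0$. Also
$\cT0\le CM(1+|v|)$. Hence
\[
\Delta_K:=\sup_{Y\in\cY_J}\sum_{z\in Y}\int_0^T
(\cT0-\one_{s>1/K}\cT_K0)(s,z,\dot z)\,ds\to0 .
\]
We have $1-S(Y,t)=\sum_z\int_0^t\cT L(s,z,\dot z)S(Y,s)\,ds$ and
$0\le\cT L-\cT_KL\le\cT0-\cT_K0$. Therefore
\begin{equation}\label{recS}
|1-S-R_KS|\le\Delta_K+o(1).
\end{equation}

\medskip\noindent(ii) \emph{Repeated entries.} We claim that the terms of $R_K1$
in which $\gamma_B$ has more than one entry with $Y$ total $o(1)$. By separation,
two paths of the limiting family coincide at finitely many times. Fix $z\in Y$ and
a time $s$ that is neither one of these nor a break time. Consider a history with
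$\eps=0$ rooted at $(s,z(s))$.

Boosting it while keeping its positions at time $s$ fixed shows, as in
Lemma~\ref{conv}, that for almost every $(V,h)$ it has no coincidence with $Y$ at
other times. At time $s$ the root coincides only with $z$. For $l\ne i$, the
vector $y_l(s)-z(s)$ is a nonzero linear function of $V$, so for almost every $V$
the point $y_l(s)$ lies on no path of $Y$. Near time $s$ the root and $z$ are
linear, so their approximations have only one entry there. The claim now follows
from Lemma~\ref{conv}.

\medskip\noindent(iii) \emph{The recursion for $S_\eta$.} Let $\eta<1/K$, and
consider the first entry in $(\eta,t]$ of the system without $D$ with $Y$. Let
$E_B$ be the event that it occurs at a time $s>1/K$, that the sphere involved has
cluster $B$ at that time, and that $B$ is a $K$-tree. Up to null sets, $E_B$ says
two things:
\begin{itemize}
\item $B$ is a $K$-tree, and the first entry of $\gamma_B$ with $Y$ in $(\eta,t]$
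occurs at a time $s>\max(1/K,t_*)$;
\item the system without $D\cup B$ does not meet $\gamma_B$ up to time $s$, and
has no entry with $Y$ in $(\eta,s]$.
\end{itemize}
By \eqref{ex2} the time $s$ in the first item has no atoms, and it is independent
of the system without $D\cup B$. So ties have probability zero, and the $E_B$ are
almost surely disjoint.

Given the velocities in $B$, the probability of the second item differs from
$S_\eta(D\cup B,Y\cup\gamma_B,s)$ by at most the probability that the system
without $D\cup B$ meets $\gamma_B$ by time $\eta$. Integrate this error against
$\pi_N$, beginning with the boost $w$. By \eqref{boost}, the entries after time
$1/K$ give a factor $C_K/N$, and what remains is the sum in Lemma~\ref{early}.
Together with (ii), this shows that
\begin{equation}\label{rec1}
\limsup_{\eta\to0}\limsup_{N\to\infty}
\int\Big|\sum_B\pr(E_B)-R_KS_\eta\Big|\,d\pi_N=0 .
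\end{equation}

Take $K'>1/\eta$. Suppose that there is an entry in $(\eta,t]$ but no $E_B$
occurs. Then the first entry is made by a $K'$-bad sphere, or it is counted in
$R_{K'}1$ and not in $R_K1$. The second case has probability at most
$R_{K'}1-R_K1\le\Delta_K+o(1)$. By \eqref{boost} and \eqref{speed}, the
probability of the first has $\pi_N$-integral at most
$C_J\eta^{-d}\sup_{|D|\le J}\E Z^D_{K'}/N$. By Theorem~\ref{bad}, this vanishes as
$N\to\infty$ and then $K'\to\infty$, with $\eta$ fixed. Combining this with
\eqref{recS} and \eqref{rec1}, we find
\begin{equation}\label{step}
\Err(\pi)\le\Err(\pi R_K)+C_J\Delta_K .
\end{equation}

\medskip\noindent(iv) \emph{Iteration.} We first check that $\pi R_K$ is a probe
once a part of arbitrarily small asymptotic mass is removed. For $Y=Y_0^w$, write
the velocities in $B$ as $v_l=U_l+w$. Whether a history is clean, and when its
paths have entries with $Y$, depends only on $U$ and $Y_0$. By Lemma~\ref{exact}
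and \eqref{boost}, the relevant $U$ have Lebesgue measure at most $C_KN^{-|B|}$,
counted with the number of entries. The densities $p_l$ are bounded. Summing over
$B$ gives the second property of a probe.

As for separation, the velocities of a history at any given time are an
orthogonal image of $V$, and $Y$ has at most $J^2$ velocities. By
Lemma~\ref{conv}, for $J'\ge J$ the families $Y\cup\gamma_B$ that are not
$J'$-separated therefore carry mass at most $C_KJ'^{-d}+o(1)$. We remove them.

Since $|S_\eta-S|\le1$, we can apply \eqref{step} $j$ times, making each error as
small as we wish. It follows that $\Err(\pi)$ is at most the supremum, over large
$K_1,\dots,K_j$, of the upper limit of the mass of $\pi_NR_{K_1}\cdots R_{K_j}$.

Let $B_1,\dots,B_j$ be the successive sets added, and put $W_0=J(1+J^2)$ and
$W_k=W_{k-1}+W(B_k)$. After $k$ steps the family satisfies
$\sum_z(1+|\dot z|)\le2W_k$. By \eqref{F}, the next kernel, weighted by
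$e^{W(B_{k+1})/4}/W_k$, gives the new time a density at most $2C_0M$. The times
decrease, and
\[
W_0W_1\cdots W_{j-1}\le W_j^j\le j!\,4^je^{W_j/4}.
\]
So the mass is at most
\[
C_J\,j!\,4^je^{W_0/4}\,\frac{(2C_0MT)^j}{j!}=C_Je^{W_0/4}(4\theta)^j .
\]
As $4\theta<1$, letting $j\to\infty$ gives $\Err(\pi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{flow} and~\ref{reduce} and Proposition~\ref{limit}, it remains to
prove \eqref{concl} in Setup~\ref{setup}. Let $\psi\ge0$ be Lipschitz with compact
support, fix $t\in(0,T]$, and put
\[
X_K=\frac1N\sum_A\Psi_t(\gamma_A)\,
\one\{A\text{ is a $K$-tree and a cluster at time }t\}.
\]
Then $|\int\psi\,d\mu_N(t)-X_K|\le\|\psi\|_\infty Z_K^\emptyset/N$. Consider the
measures
\[
\pi_N=\frac1N\sum_A\E\big[\one_{A\text{ is a $K$-tree}}\,\one_{t_*<t}\,
\Psi_t(\gamma_A)\,\delta_{(A,\gamma_A,t)}\big].
\]
Use one velocity in $A$ as the boost. By Lemma~\ref{exact} and the argument for
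separation in step (iv) above, these measures form a probe up to an arbitrarily
small mass.

A $K$-tree $A$ with $t_*<t$ is a cluster at time $t$ exactly when the system
without $A$ does not meet $\gamma_A$ by then. Lemma~\ref{early},
Theorem~\ref{void} and Lemma~\ref{conv} therefore give
\[
\E X_K\to m_K:=\sum_{n\le K}\nu_n^K[\one_{t_1>1/K}\one_{t_*<t}\,S(\gamma,t)\Psi_t].
\]

In $\E X_K^2$ the diagonal terms total $O(1/N)$, and the other nonzero terms have
disjoint sets $A,A'$. Given their velocities, the probability that both are
clusters is at most $S_\eta(A\cup A',\gamma_A\cup\gamma_{A'},t)$. The analog of
$\pi_N$ for disjoint pairs, normalized by $N^{-2}$, is again a probe up to an
arbitrarily small mass. Since $S$ is multiplicative, Theorem~\ref{void} gives
$\limsup_N\E X_K^2\le m_K^2$. Hence $X_K\to m_K$ in $L^2$. By \eqref{rep},
$m_K\uparrow\iint\psi f(t)$. With Theorem~\ref{bad}, this proves convergence in
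$L^1$ at the fixed time $t$.

A sphere that collides during $[t,t']$ is $K$-bad at time $T$, or it belongs to a
$K$-tree with a collision time in $[t,t']$. By \eqref{ex3} and conservation of
energy,
\[
\E\Big|\int\psi\,d\mu_N(t)-\int\psi\,d\mu_N(t')\Big|
\le C_\psi\big(C_K|t-t'|+\E Z_K^\emptyset/N\big).
\]
Since $\iint\psi f(t)$ is continuous in $t$, the convergence is uniform on
$[0,T]$. Finally, the weak form of \eqref{boltz} shows that the $f(t)$ are
probability densities and form a tight family. So \eqref{concl} extends to all
bounded continuous $\psi$.
\end{proof}

\section{Final remarks}\label{secfinal}

On Lanford's time scale, independence of the velocities is enough for the
Boltzmann equation, and the arrangement of the positions matters only through
their density and through (H3). Several questions remain. Does
Theorem~\ref{main} hold on the whole lifespan of a regular solution, as in
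\cite{DHM}? Our argument cannot show this, since it needs typical clusters to be
of bounded size, and a giant cluster is expected to form in finite time
\cite{PSW}. How quickly may the noise in Section~\ref{secnoise} tend to zero with
$N$? And what are the fluctuations of $\mu_N(t)$ when the spheres start on a
lattice?

\end{document}
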